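\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P^2}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\renewcommand{\O}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Car}{\mathsf C}
\newcommand{\DD}{\mathfrak D}
\newcommand{\eHK}{e_{\mathrm{HK}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Limit Hilbert-Kunz multiplicity in complexity two]{Existence of the Limit Hilbert-Kunz Multiplicity in Complexity Two}
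\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert-Kunz multiplicities of the reductions mod $p$ of a homogeneous ideal converge as $p\to\infty$ whenever the grading has complexity at most two. This covers all rings of dimension two, graded or not, and all positively graded rings of dimension three, with no hypothesis on the singularities. The main step shows that for a vector bundle $V$ on a smooth projective surface, $h^0(F^*V)/p^2$ converges to a number defined in characteristic zero by nilpotent Higgs bundles. We also give the optimal rate of convergence for cones over smooth curves, and treat sums of polynomials in disjoint variables.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a finitely generated $\Z$-algebra, let $d=\dim R_\Q$, and let $I$ be an ideal with $R_\Q/IR_\Q$ finite-dimensional. Write $R_p$ and $I_p$ for the reductions mod $p$, and $\ell$ for dimension over the ground field. The Hilbert-Kunz multiplicity of Kunz and Monsky \cite{Mo1}, and its candidate analogue in characteristic zero, are
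\[
\eHK(I_p,R_p)=\lim_{n\to\infty}\frac{\ell(R_p/I_p^{[p^n]})}{p^{nd}},
\qquad
\eHK^\infty(I,R)=\lim_{p\to\infty}\eHK(I_p,R_p).
\]

For homogeneous ideals in the cone over a smooth projective curve, Trivedi \cite{Tr2} proved that the second limit exists, building on \cite{Br,Tr1}. In the same setting Brenner, Li and Miller \cite{BLM} showed that $\ell(R_p/I_p^{[p^n]})/p^{2n}=\eHK^\infty(I,R)+O(1/p)$ for each fixed $n$. They asked whether a single Frobenius power computes $\eHK^\infty$ whenever it exists. That question has since been answered affirmatively, by P\'erez and Yao, Tucker, Trivedi and Smirnov; see \cite{PY,Tr3,Sm}. What remains is existence.

{\bf Question.} \ Does $\eHK^\infty(I,R)$ always exist?

This is open even for hypersurfaces \cite{CR}. Beyond graded dimension two, the cases known to us are special families in which one can compute. They include toric rings, diagonal hypersurfaces \cite{GM}, Segre products of curves \cite{Tr3}, and the simple singularities \cite{Me,CR}.

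Suppose that $R$ is $\Z^l$-graded, where $l=0$ is allowed. We say that $R$ has \emph{complexity at most two} if, on each $d$-dimensional component of $R_{\Qb}$, the field of homogeneous fractions of degree zero has transcendence degree at most two. Our main result is the following.

\noindent{\bf Theorem~\ref{main}.} \emph{If $R$ has complexity at most two and $I$ is homogeneous, then $\eHK^\infty(I,R)$ exists, and}
\[
\lim_{p\to\infty}\ \sup_{n\ge1}\left|\frac{\ell(R_p/I_p^{[p^n]})}{p^{nd}}-\eHK^\infty(I,R)\right|=0 .
\]

The hypothesis holds for every ring with $d\le2$ and for every positively graded ring with $d=3$. It also holds, in any dimension, for hypersurfaces defined by a polynomial with at most four terms and no monomial factor. The setting of \cite{Tr2,BLM} has complexity one. There we improve the error $O(1/p)$ of \cite{BLM} to the optimal $O(1/p^2)$, uniformly in $n$ (Theorem~\ref{curves}). We do not settle the Question in general.

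On a curve, one descends the Harder-Narasimhan filtration of $F^*V$ by means of the canonical connection \cite{SB,Tr2,La}. On a surface, slopes do not control $h^0$, and we use a maximal destabilizing subobject for the tilt stability of \cite{Bri,AB}. Bounding sections in this way is an idea found in \cite{Fe,LR}, and Frobenius pullbacks of tilt-semistable objects are studied in \cite{LLPZ}. The difficulty here is that the subobject is not a subsheaf. It inherits only a meromorphic connection, whose $p$-curvature need not vanish. We show that this connection has regular singularities and nilpotent $p$-curvature. On a ramified cover, the correspondence of Ogus and Vologodsky \cite{OV} then produces Higgs bundles in a bounded family, and these can be moved to all large characteristics.

Section~\ref{background} collects background and defines the limit in characteristic zero. Section~\ref{bundles} constructs the subobject and studies its connection. Section~\ref{mainresult} proves the theorems for surfaces and for rings. Section~\ref{sums} extends the existence theorem of Gessel and Monsky from diagonal hypersurfaces to sums of polynomials in disjoint variables.

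Throughout, $F$ is the absolute Frobenius morphism, and asymptotic notation refers to $p\to\infty$.

\section{Preliminaries and Background}
\label{background}

{\bf Basic set-up}

Surfaces are smooth, connected and projective. A reflexive sheaf on a surface is locally free. It is determined by its stalks at the generic points of curves, which we call its \emph{lattices}.

For each prime $p$ fix a place of $\Qb$ over $p$, with residue field $k_p$. Fix a nonprincipal ultrafilter $\mathcal U$ on the primes. The field $\KK=\prod k_p/\mathcal U$ is algebraically closed and contains $\Qb$. A finite diagram of varieties, sheaves and maps over $\KK$ is defined over a smooth $\Z$-subalgebra $T\subset\KK$. The inclusion is represented by homomorphisms $T\to k_p$, so the diagram has reductions over the fields $k_p$.

A sequence of objects over the $k_p$ is \emph{bounded} if it arises in this way. This holds as soon as the objects occur in a family of finite type over $\Z$. Effective divisors of bounded degree and sections of a bounded sheaf are examples. Since $T$ is smooth, a bounded surface with a bounded simple normal crossings divisor lifts to $W_2(k_p)$.

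Up to the end of the proof of Theorem~\ref{surface}, assertions are made for all $p$ in some member of $\mathcal U$. We omit $p$ from the notation for reductions.

\begin{lemma}\label{sections}
Let $Y$ be a bounded surface with a bounded very ample divisor $H$. Let $W\subset\O(cpH)^{N}$ be a locally free subsheaf, with $c$ and $N$ bounded.

(i) $h^0(W(jH))-h^0(W((j-1)H))=O(p)$, uniformly for $j\le p$.

(ii) If $f\colon Y'\to Y$ is a bounded generically finite map of surfaces, and $M$ is a bounded line bundle on $Y'$, then $h^0(f^*W\otimes M)=\deg f\cdot h^0(W)+O(p)$.
\end{lemma}

\begin{proof}
For (i), restrict to a general member of $|H|$. For (ii), there are inclusions $\O(-c'H)^{\deg f}\subset f_*M\subset\O(c'H)^{\deg f}$ with $c'$ bounded. Apply the projection formula and (i).
\end{proof}

The lemma applies to $F^*V$ for any bounded bundle $V$, since $V$ embeds in some $\O(cH)^N$.

{\bf Connections and Higgs bundles}

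The $p$-curvature of a flat connection on a bundle $A$ is a horizontal map $\psi\colon A\to A\otimes F^*\Omega$ with commuting components. It vanishes if and only if $A$ is a Frobenius pullback with its canonical connection. For a closed form $\eta$, the $p$-curvature of $d+\eta$ is $F^*(\eta-\Car\eta)$, where $\Car$ is the Cartier operator \cite{Ka1,Ka2}. We need three further results.

(a) \cite[Theorem 2.8]{OV}. Suppose $Y$ lifts to $W_2(k_p)$. There is an exact equivalence $\Car^{-1}$ from Higgs sheaves that are nilpotent of level less than $p$ to flat sheaves whose $p$-curvature is nilpotent of level less than $p$. Locally $\Car^{-1}\E\cong F^*\E$, and $\Car^{-1}(\E,0)=F^*\E$. Filtering $\E$, one sees that $\Car^{-1}$ multiplies $\ch_i$ by $p^i$.

(b) \cite{DI}, \cite[\S10]{EV}. Suppose $(Y,D)$ is a simple normal crossings pair that lifts to $W_2(k_p)$. On an open cover there are linear maps $\zeta_\lambda\colon F^*\Omega(\log D)\to\Omega(\log D)$, and there is a cocycle $h_{\lambda\lambda'}\colon F^*\Omega(\log D)\to\O$, such that $\zeta_\lambda(F^*\omega)$ is closed and
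\[
\Car\zeta_\lambda(F^*\omega)=\omega,\qquad
d\,h_{\lambda\lambda'}(F^*\omega)=(\zeta_\lambda-\zeta_{\lambda'})(F^*\omega).
\]

(c) \cite[Theorem 4.4]{La}. On a bounded polarized surface, the torsion-free sheaves with bounded rank and degree, with $\mu_{\max}$ bounded above and $\chi$ bounded below, form a bounded family.

We also use the following standard observation.

\begin{lemma}\label{slopes}
Let a torsion-free sheaf of bounded rank on a bounded polarized surface carry a connection or a Higgs field. Then its $\mu_{\max}$ is within $O(1)$ of the largest slope of an invariant subsheaf. Its $\mu_{\min}$ is within $O(1)$ of the least slope of an invariant quotient.
\end{lemma}

\begin{proof}
Embed $\Omega$ in $\O(cH)^N$. A step $A'\subset A$ of the Harder-Narasimhan filtration at which the slopes drop by more than $cH^2$ is invariant, because the linear map $A'\to(A/A')\otimes\Omega$ vanishes. Use the first and the last such step.
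\end{proof}

{\bf The limit in characteristic zero}

Let $V$ be a vector bundle on a surface $X$ over $\Qb$. A \emph{test datum} for $V$ consists of a polarized surface $(Y,H)$, generically finite maps $f_1,\dots,f_e\colon Y\to X$, a nilpotent Higgs bundle $(\E,\theta)$ on $Y$, and a Higgs map
\[
\phi\colon(\E,\theta)\longrightarrow\Big(\bigoplus_i f_i^*V,\,0\Big).
\]
We require that every nonzero torsion-free Higgs quotient of $\E$ have positive degree, and that every nonzero Higgs subsheaf of $\ker\phi$ have negative degree. The choice $\E=0$ is allowed. Set
\[
\gamma(V)=\sup\frac{\ch_2(\E)}{\sum_i\deg f_i},
\]
the supremum being taken over all test data.

Saturated subsheaves violating either requirement form a bounded family by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. Hence, in a family, the requirements hold at the geometric generic point if and only if they hold on a dense open set. In particular, test data over $\Qb$ reduce to test data mod $p$. Also, a bounded sequence of test data gives one over $\KK$, and this specializes to one over $\Qb$ with the same numerical invariants.

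\section{Asymptotic Lemmas for Bundles}
\label{bundles}

Fix $X$ and $V$ as above, a finite map $\pi\colon X\to\PP$ of degree $e$, and $0<\epsilon<1/4$. In characteristic $p$ put
\[
E=\pi_*F^*V,\qquad a=\lceil\epsilon p\rceil .
\]
Lemma~\ref{sections} applies to $E$. The canonical connection of $F^*V$ gives a flat connection $\nabla\colon E\to E\otimes\Omega(\Delta)$ with zero $p$-curvature, where $\Delta$ is a fixed divisor.

{\bf Notation}

On $\PP$, let $\mathcal T$ consist of the coherent sheaves all of whose nonzero torsion-free quotients have positive degree. Let $\mathcal F$ consist of the torsion-free sheaves with $\mu_{\max}\le0$. Let $\A$ be the tilted abelian category, whose objects are the complexes $Q$ with $\mathcal H^{-1}(Q)\in\mathcal F$, $\mathcal H^0(Q)\in\mathcal T$ and no other cohomology. The degree is nonnegative on $\A$.

For a bundle $W$, let $W^+$ be its largest subsheaf in $\mathcal T$. The subobjects of $W^+$ in $\A$ are the sheaf maps $A\to W$ with $A\in\mathcal T$ and kernel in $\mathcal F$. We call such maps \emph{admissible}.

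For an integer $0\le s\le a/2$ define
\[
\Phi_s=\ch_2+s\deg-\tfrac12a^2\rk,\qquad \varphi_s(t)=\tfrac12(t^2+2st-a^2).
\]
Then $\varphi_s(t)<0$ for $|t|\le a/2$, and $\varphi_s(t)>0$ for $|t|\ge2a$. A sheaf in $\mathcal T$ is \emph{$s$-positive} if $\Phi_s>0$ on all of its nonzero quotients in $\A$.

Bogomolov's inequality holds on $\PP$ in every characteristic, since $\chi(Q,Q)\le1$ for stable $Q$. So a torsion-free sheaf with Harder-Narasimhan ranks $r_i$ and slopes $\mu_i$ satisfies
\begin{equation}\label{bog}
\Phi_s(Q)\le\sum r_i\varphi_s(\mu_i).
\end{equation}
Let $t$ be an integer with $|t|\ge2a$. By convexity, $\varphi_s(\mu)<(\mu/t)\varphi_s(t)$ for $0\le\mu/t<1$. Therefore
\begin{equation}\label{convex}
\text{if all }\mu_i/t\ge0\text{ and }|\deg Q|\le|t|,\text{ then }\Phi_s(Q)<\varphi_s(t)\text{ or }Q\cong\O(t).
\end{equation}

An admissible map has $0\le\deg A\le\deg W^+$. By \eqref{bog}, $\Phi_s$ is bounded above on admissible maps, and it takes values in $\frac12\Z$. Among those maximizing $\Phi_s$, choose one of least degree, $A_s\to W$, and call its kernel $B_s$.

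{\bf The destabilizing bundle}

\begin{lemma}\label{tilt}
(i) $A_s$ is an $s$-positive bundle, with $\mu_{\min}(A_s)>a/2$ and $\mu_{\max}(B_s)<-a/2$.

(ii) If $U$ is $s$-positive, then $\Hom(U,\cone(A_s\to W))=0$ and $\Hom(U,A_s)=\Hom(U,W)$.

(iii) If $c\ge0$ and $s+3c\le a/2$, then $A_s(-c)$ is $(s+3c)$-positive.

(iv) $A_s(2a+1)$ is globally generated, and $h^0(W(-2a))\le\chi(A_s(2a))$.
\end{lemma}

\begin{proof}
(i) Passing to the double dual preserves admissibility and increases $\ch_2$, so $A_s$ is reflexive. Suppose a slope bound failed. We could replace $A_s$ by its part with slopes greater than $a/2$, or divide it by the part of $B_s$ with slopes at least $-a/2$. By \eqref{bog}, either operation would increase $\Phi_s$.

A quotient of $A_s$ in $\A$ has $\Phi_s\ge0$ by maximality. If $\Phi_s=0$ on it, then it has degree zero, by the minimality of $\deg A_s$. But an object of degree zero has $\mathcal H^0$ of finite length and $\mathcal H^{-1}$ semistable of slope zero. So it has $\Phi_s>0$ unless it vanishes.

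(ii) The cone is an extension of $W/W^+\in\mathcal F$ by $W^+/A_s\in\A$. There are no maps from $U$ to the former. All subobjects of the latter have $\Phi_s\le0$, so the image of a map from $U$ is zero. The last assertion follows since $\Hom(U,B_s)=0$.

(iii) We have $c\le a/6$, so $\mu_{\min}(A_s(-c))>a/3$. Apply the construction to the bundle $A_s(-c)$ with parameter $s+3c$. This gives $A'\to A_s(-c)$, whose cokernel $Q$ in $\A$ has $\Phi_{s+3c}(Q)\le0$. Moreover $\rk Q\le\rk\mathcal H^0(Q)\le3\deg Q/a$. By (i), the map $A'(c)\to A_s$ is admissible. Its cokernel $Q(c)$ satisfies
\[
\Phi_s(Q(c))=\Phi_s(Q)+c\deg Q+c(s+c/2)\rk Q\le\Phi_{s+3c}(Q)\le0 .
\]
Thus $Q=0$ and $A_s(-c)=A'$.

(iv) Let $t=-2a-3$, and consider an extension $0\to\O(t)\to U\to A_s\to0$. The map $U^+\to A_s$ is admissible, so $Q=U/U^+$ has $\Phi_s(Q)\ge\varphi_s(t)$. The cokernel of $\O(t)\to Q$ is a quotient of $A_s$, so $\deg Q\ge t$. By \eqref{convex}, $Q\cong\O(t)$. As this is not a quotient of $A_s$, the map $\O(t)\to Q$ is an isomorphism, and the extension splits.

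By Serre duality $H^1(A_s(2a))=0$. Also $H^2(A_s(m))=0$ for $m\ge0$, by (i). So $A_s$ is $(2a+1)$-regular. Finally, $\O(2a)$ is $s$-positive by \eqref{convex}. Hence (ii) gives $h^0(W(-2a))=h^0(A_s(-2a))\le h^0(A_s(2a))=\chi(A_s(2a))$.
\end{proof}

From now on $W=E$, so that $\deg E^+=O(p)$. Put $\kappa=8(1+\deg E^+)/a$, which is bounded, and choose $s$ maximizing $\deg A_s-\kappa s$. Then $s\le a/8$, and
\begin{equation}\label{lip}
\deg A_{s+j}-\deg A_s\le\kappa j\qquad(0\le j\le a/4).
\end{equation}
Write $\alpha\colon A\to E$ for $A_s\to E$, and $B$ for its kernel. The rank $r$ of $A$ is at most $2\deg E^+/a$. So it is bounded, and we may take it to be constant. Lemma~\ref{sections}(i), Lemma~\ref{tilt}(iv) and Riemann-Roch give
\begin{equation}\label{BN}
h^0(X,F^*V)=h^0(E)\le\ch_2(A)+c_0\epsilon p^2,
\end{equation}
with $c_0$ independent of $\epsilon$. For the rest of this section we assume $r>0$.

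Let $\K$ be the complex $\mathcal End(A)\xrightarrow{\alpha}\mathcal Hom(A,E)$, placed in degrees $0$ and $1$. The next lemma says that $\alpha$ is rigid up to bounded poles.

\begin{lemma}\label{rigid}
Let $f\colon Y\to\PP$ be a bounded generically finite map of surfaces, and let $M$ be a bounded bundle on $Y$. Then $\HH^0(f^*\K\otimes M)=0$. Moreover, for some bounded effective divisor $Z$, the map
\[
\HH^1(f^*\K\otimes M)\longrightarrow\HH^1(f^*\K\otimes M(Z))
\]
is zero.
\end{lemma}

\begin{proof}
First let $Y=\PP$ and $M=\O(c)$ with $c\ge0$. Then $\HH^0=\Hom(A,B(c))$ vanishes by Lemma~\ref{tilt}(i).

Since $A$ is $(s+3c)$-positive, it is a subobject of $A_{s+3c}$ in $\A$. Let $Q$ be the quotient. As $\mathcal H^{-1}(Q)\subset B$ and $\mathcal H^0(Q)$ is a quotient of $A_{s+3c}$, we get from \eqref{lip}
\[
\tfrac a2\big(\rk\mathcal H^{-1}(Q)+\rk\mathcal H^0(Q)\big)\le\deg Q\le3\kappa c .
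\]
So both ranks vanish, and $A\subset A_{s+3c}\subset A(Z)$ as sheaves, with $\deg Z\le3\kappa c$. Now $\HH^1(\K(c))=\Hom(A(-c),\cone\alpha)$. The map in the statement factors through $\Hom(A(-c),\cone(A_{s+3c}\to E))$, which is zero by Lemma~\ref{tilt}(ii) and (iii).

In general, an embedding $f_*M\subset\O(c)^N$ gives the first assertion. Over $\KK$, the complex $Rf_*M$ is a free sheaf outside some curve $\{h=0\}$. Hence multiplication by a power of $h$ on $Rf_*M$ factors through some $\O(c)^N$. The projection formula reduces the second assertion to the case already treated.
\end{proof}

\begin{lemma}\label{connection}
The bundle $A$ has a flat meromorphic connection $\nabla$, with bounded polar divisor, for which $\alpha$ is horizontal.
\end{lemma}

\begin{proof}
Choose local connections $\nabla_\lambda$ on $A$. The pair $(\nabla_\lambda-\nabla_{\lambda'},\ \alpha\nabla_\lambda-\nabla\alpha)$ is a $1$-cocycle of $\K\otimes\Omega(\Delta)$. By Lemma~\ref{rigid} it is a coboundary once bounded poles are allowed. Correcting the $\nabla_\lambda$ accordingly gives $\nabla$. Its curvature is linear, has bounded poles and is killed by $\alpha$. So it vanishes by Lemma~\ref{rigid}.
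\end{proof}

{\bf Eigenvalues of the $p$-curvature}

The $p$-curvature $\psi$ of $A$ satisfies $\alpha\psi=0$, and its polar divisor is at most $p$ times a bounded divisor. The coefficients of its characteristic polynomial are horizontal. They are therefore Frobenius pullbacks of symmetric differentials with bounded poles, and these are bounded. The components of $\psi$ commute, so the polynomial is a product of linear factors over an algebraic closure of the function field. This is a closed condition on the coefficients, and so it also holds over $\KK$.

We can thus choose a bounded generically finite map of surfaces $f\colon Y\to\PP$, and distinct bounded rational $1$-forms $\omega_j$ on $Y$, such that $\psi$ has eigenvalues $F^*\omega_j$ on $P=f^*A$. We arrange that $Y$ dominates a Galois closure of $\pi$, so that there are $e$ distinct maps $f_i\colon Y\to X$ with $\pi f_i=f$. We also arrange that there is a bounded simple normal crossings divisor $D$, outside which $\nabla$ is regular, with
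\[
\nabla P\subset P\otimes\Omega(\log D)(bD),\qquad b\text{ bounded}.
\]
Put $n=\deg f$ and $L=f^*\O(1)$, and fix a bounded very ample divisor $H_Y$.

Let $K$ be the function field of $Y$. Write $G=P\otimes K=\bigoplus G_j$ for the decomposition into generalized eigenspaces, with ranks $r_j$ and projectors $e_j$. Choose a bounded rational vector field $\partial$ for which the $\omega_j(\partial)$ are distinct. Then $e_j$ is a polynomial of degree less than $r$ in $\psi(\partial)$, whose coefficients are $p$th powers of bounded rational functions. In particular, $e_j$ is horizontal.

Let $r_j\eta_j$ be a local connection form of the line bundle $\det(P\cap G_j)$. Then $\eta_j$ is closed, and $\omega_j=\eta_j-\Car\eta_j$. Twisting $G_j$ by $d-\eta_j$ makes its $p$-curvature nilpotent. Hence
\begin{equation}\label{flag}
G_j\text{ has a flag of subconnections with quotients }(K,d+\eta_j).
\end{equation}

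Since $b<p$, the complex $\Omega^\bullet(\log D)(bD)/\Omega^\bullet(\log D)$ is exact. Indeed, filter it by adding one component $\{x=0\}$ at a time; the Lie derivative along $x\partial_x$ acts on the graded piece by a nonzero scalar. So there is a unique $g_j\in H^0(\O(bD)/\O)$ with $\eta_j\equiv dg_j$ modulo logarithmic forms. The operator $\Car$ kills exact forms and preserves logarithmic ones, so also $\omega_j\equiv dg_j$. In particular, $g_j=0$ if $\omega_j=0$.

The principal parts $g_j$ are bounded. We blow up $Y$ over $\KK$ to make the fractional ideals $\O+\O g$ invertible for all $g=g_j$ and $g=g_j-g_k$, and we replace $D$ by its reduced total transform. Then at each point, each such $g$ is either regular or the reciprocal of a monomial in the equations of $D$, up to a unit. In the second case $dg/g$ is a nonvanishing logarithmic form. Write $\ord_\Gamma$ for the order along a curve $\Gamma$, with forms measured in $\Omega(\log D)$. We obtain:
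\begin{equation}\label{separate}
\text{if }g_j-g_k\text{ has a pole at }y\in\Gamma,\text{ then }\ord_\Gamma(\omega_j-\omega_k)\le0 .
\end{equation}

Call a rational section of $P$ \emph{moderate} if its polar divisor is at most $p$ times a bounded divisor. By Lemma~\ref{tilt}(iv), the lattices of $P$ along $D$ are generated by moderate sections. The projectors $e_j$ preserve moderate sections, and so does $\nabla_\partial$ for every bounded rational vector field $\partial$.

\begin{lemma}\label{enlarge}
Let $P\subset P'\subset P(b'D)$ be a bundle, with $b'$ bounded, whose lattices along $D$ are generated by moderate sections. Then for some $m=O(p)$, global sections generate $P'(mH_Y)$ at the generic points of $D$. Moreover $\ch_2(P')\ge n\ch_2(A)-O(p)$.
\end{lemma}

\begin{proof}
Take a moderate generator along a component $\Gamma$. Multiply it by $\sigma^p$, where $\sigma$ is a section of a bounded multiple of $H_Y$ that does not vanish on $\Gamma$ and clears the other poles. This proves the first assertion.

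Consequently $(P'/P)(mH_Y)$ has a subsheaf of finite colength that is filtered by a bounded number of structure sheaves of subschemes of $b'D$. The Euler characteristic of such a subscheme is at least that of its divisorial part, so it is bounded below. Hence $\chi(P'/P)\ge-O(p)$. Since $c_1(P'/P)$ is bounded, Riemann-Roch finishes the proof.
\end{proof}

\begin{lemma}\label{projector}
Let $\Gamma$ be a curve, and let $J$ be a set of indices such that $\ord_\Gamma(\omega_j-\omega_k)\le0$ for $j\in J$ and $k\notin J$. Then $e_J=\sum_{j\in J}e_j$ is regular along $\Gamma$ if $\Gamma\not\subset D$, and has a pole of order at most $r^2b$ if $\Gamma\subset D$.
\end{lemma}

\begin{proof}
If $\Gamma\not\subset D$, then $\psi$ is regular along $\Gamma$ and the two groups of eigenvalues stay apart modulo $\Gamma$. The Chinese remainder theorem applies.

Let $\Gamma\subset D$. Put $G_J=e_JG$ and $M=\Hom(G/G_J,G_J)$, with the lattice induced by $P$. By \eqref{flag}, $M$ has a flag whose quotients have rank one and $p$-curvature $F^*(\omega_j-\omega_k)$, with $j\in J$ and $k\notin J$.

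In such a quotient, $\ord_\Gamma\nabla u\le\ord_\Gamma u$ for all $u\ne0$. Otherwise the connection form in the basis $u$ would vanish along $\Gamma$ as a logarithmic form. The same would then hold for the $p$-curvature, contrary to the hypothesis.

It follows by induction on the rank that
\[
\ord_\Gamma u\ge\ord_\Gamma\nabla u-(\rk M-1)b\qquad(u\in M).
\]
Indeed, the image of $u$ in the last quotient lifts to some $u_1$ with $\ord_\Gamma u_1\ge\ord_\Gamma\nabla u$. Then $u-u_1$ lies in the preceding step of the flag, and $\ord_\Gamma\nabla(u-u_1)\ge\ord_\Gamma\nabla u-b$.

Now take a linear projector $e'$ onto $G_J$ that preserves the lattice of $P$. Apply the inequality to $u=e_J-e'$, for which $\nabla u=-\nabla e'$ has order at least $-b$.
\end{proof}

The next lemma rules out irregular singularities. They would allow us to slide the lattices along a line on which $\ch_2$ is affine, and this is incompatible with maximality.

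\begin{lemma}\label{regular}
All the $g_j$ are zero.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the polar divisor of $g_j$. For $y\in Y$, write $j\sim_yk$ if $g_j-g_k$ is regular at $y$. By \eqref{separate}, Lemma~\ref{projector} applies to each class $J$ of $\sim_y$ and each curve through $y$.

Define a bundle $P^{(0)}\supset P$, equal to $P$ outside $D$, as follows. Its lattice along a component $\Gamma$ of $D$ is generated from that of $P$ by the commuting projectors $e_J$ attached to all the points of $\Gamma$. Lemma~\ref{enlarge} applies to $P^{(0)}$. By reflexivity, $P^{(0)}=\bigoplus_Je_JP^{(0)}$ near any point $y$, where $J$ runs over the classes of $\sim_y$.

Near $y$, the principal part $g_j$ and the divisor $\Pi_j$ depend only on the class $J$ of $j$. For $t\in\Z$ put
\[
P^{(t)}=\bigoplus_Je_JP^{(0)}(t\Pi_J).
\]
These local definitions glue, since the partition at a nearby point is coarser. The operator $\sum g_Je_J$ induces local isomorphisms $P^{(t)}/P^{(t-1)}\to P^{(t+1)}/P^{(t)}$. These also glue, because the operator is well defined up to one that preserves every $P^{(t)}$. So in the Grothendieck group
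\[
[P^{(t)}]=[P^{(0)}]+t[Q],\qquad \rk Q=0,\qquad c_1(Q)=\sum r_j\Pi_j .
\]
Since $\alpha$ kills $G_j$ when $\omega_j\ne0$, and $\Pi_j=0$ when $\omega_j=0$, it maps every $P^{(t)}$ into $f^*E$.

On $Y$ define $\Phi_\sigma=\ch_2+\sigma\,c_1\cdot L-\frac12na^2\rk$. Put $t=\lfloor p^{3/4}\rfloor$ and $m=\lfloor p^{1/2}\rfloor$. We claim that for $P'=P^{(\pm t)}$ and $\sigma\in\{s,s+m\}$,
\begin{equation}\label{opt}
\Phi_\sigma(P')\le n\Phi_\sigma(A_\sigma)+O(p).
\end{equation}
Choose an embedding $f_*\O\subset\O(c)^n$. It gives a map $f_*P'(-c)\to E^n$. For some $t'=o(p)$, the source contains $A(-t')^n$ with torsion quotient, and the kernel embeds in $B(t')^n$. So the map is admissible. A subobject of $(E^+)^n$ is an iterated extension of $n$ subobjects of $E^+$, whence $\Phi_\sigma(f_*P'(-c))\le n\Phi_\sigma(A_\sigma)$. Since $R^1f_*P'$ has finite length, Riemann-Roch gives $\ch_2(f_*P')\ge\ch_2(P')-O(p)$ and $\deg f_*P'=c_1(P')\cdot L+O(1)$. This proves \eqref{opt}.

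By \eqref{lip} and the maximality of $A$,
\[
\Phi_{s+m}(A_{s+m})\le\Phi_{s+m}(A)+\kappa m^2=\Phi_{s+m}(A)+O(p).
\]
By Lemma~\ref{enlarge}, $\Phi_\sigma(P^{(0)})\ge n\Phi_\sigma(A)-O(p)$. So \eqref{opt} yields $-t\Phi_s(Q)\le O(p)$ and $t\Phi_{s+m}(Q)\le O(p)$. Adding these gives $tm\,c_1(Q)\cdot L\le O(p)$. Therefore $\Pi_j\cdot L=0$ for all $j$.

Finally, $g_j$ trivializes $\O(\Pi_j)|_{\Pi_j}$, so $\Pi_j^2=0$. As $L^2>0$, the Hodge index theorem gives $\Pi_j=0$.
\end{proof}

Thus the $\eta_j$ are logarithmic. Along a component $\{x=0\}$ of $D$, take a basis $u_1,\dots,u_r$ of the lattice of $P$ adapted to a flag as in \eqref{flag}. The elements $x^{-(r-i)b}u_i$ span a lattice that is stable under logarithmic vector fields.

Let $P^{\log}\supset P$ be the smallest bundle stable under logarithmic vector fields, as in the saturation procedure of \cite{GL}. We have just seen that $P^{\log}\subset P(rbD)$. So its lattices are reached from those of $P$ by a bounded number of differentiations, and Lemma~\ref{enlarge} applies to it.

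\begin{lemma}\label{nilpotent}
The $p$-curvature $\psi$ is nilpotent.
\end{lemma}

\begin{proof}
The map $\psi$ is a section of $\mathcal End(P^{\log})\otimes F^*\Omega(\log D)$. With the notation of (b) in Section~\ref{background}, $h_{\lambda\lambda'}(\psi)$ is a cocycle of endomorphisms of $P$ with bounded poles, and it is killed by $\alpha$. By Lemma~\ref{rigid},
\[
h_{\lambda\lambda'}(\psi)=\Theta_\lambda-\Theta_{\lambda'},
\]
where the $\Theta_\lambda$ have bounded poles and $\alpha\Theta_\lambda=0$. Since $\psi$ is horizontal, $\nabla h_{\lambda\lambda'}(\psi)=\zeta_\lambda(\psi)-\zeta_{\lambda'}(\psi)$. So the forms $\nabla\Theta_\lambda-\zeta_\lambda(\psi)$ glue. The resulting global form has bounded poles and is killed by $\alpha$. It vanishes, again by Lemma~\ref{rigid}.

Taking traces on $G_j$ gives
\[
d\operatorname{tr}(e_j\Theta_\lambda)=r_j\,\zeta_\lambda(F^*\omega_j).
\]
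Applying $\Car$, we get $\omega_j=0$.
\end{proof}

{\bf Removing the poles}

Fix $N\ge1$. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz} there is a bounded finite map of surfaces $\tau\colon Y'\to Y$ with $\tau^*D=ND'$, where $D'$ has simple normal crossings and the reduced preimage of each component of $D$ is smooth.

\begin{lemma}\label{round}
There is a bundle $A'$ on $Y'$, on which $\nabla$ has no poles, such that
\[
\tau^*P^{\log}\subset A'\subset\tau^*P^{\log}(prD'),\qquad
\frac{\ch_2(A')}{\deg\tau}\ge n\ch_2(A)-\frac{C}{N}p^2-O(p).
\]
The constant $C$ does not depend on $N$. The bundle $A'$ is the reflexive hull of a sheaf generated by derivatives of local sections of $\tau^*P$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a component of $D'$. Put $P_0=\tau^*P^{\log}$. Let $P_{k+1}$ be generated by $P_k$ and its derivatives along the vector fields that are logarithmic along $D'-\Gamma$.

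In local coordinates adapted to $D'$, with $\Gamma=\{x=0\}$, we have $P_k=\sum_{i\le k}\nabla_{\partial_x}^iP_0\subset P_0(k\Gamma)$. This sheaf is stable under logarithmic vector fields, and $\nabla_{\partial_x}^k$ induces a surjection
\[
P_0(k\Gamma)|_\Gamma\longrightarrow P_k/P_{k-1}.
\]
By Lemma~\ref{nilpotent}, $\nabla_{\partial_x}^{pr}=\psi(\partial_x)^r=0$. So the chain stops before $k=pr$, at a sheaf $P^\Gamma$. Let $A'$ be the reflexive hull of $\sum_\Gamma P^\Gamma$. The connection on $A'$ is regular in codimension one, hence everywhere.

Take $m=O(p)$ as in Lemma~\ref{enlarge} for $P^{\log}$. The twist of $P_k/P_{k-1}$ by $m\tau^*H_Y-k\Gamma$ is generically globally generated on $\Gamma$. Hence
\[
\chi(P_k/P_{k-1})\ge-r\big(m\,\tau^*H_Y\cdot\Gamma+k|\Gamma^2|\big)-O(1).
\]
The sheaf $A'/P_0$ contains $\bigoplus_\Gamma P^\Gamma/P_0$ with finite colength. If $D_i$ are the components of $D$, then
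\[
\sum_\Gamma\tau^*H_Y\cdot\Gamma=\frac{\deg\tau}{N}H_Y\cdot D,\qquad
\sum_\Gamma|\Gamma^2|=\frac{\deg\tau}{N^2}\sum_i|D_i^2| .
\]
Summing over $\Gamma$ and $k<pr$ gives $\chi(A'/P_0)\ge-Cp^2\deg\tau/N-O(p)$. Conclude by Riemann-Roch and Lemma~\ref{enlarge}.
\end{proof}

\section{Main Result}
\label{mainresult}

We first put the lemmas together on a surface.

\begin{theorem}\label{surface}
For every vector bundle $V$ on a smooth projective surface $X$ over $\Qb$,
\[
\lim_{p\to\infty}\frac{h^0(X_p,F^*V_p)}{p^2}=\gamma(V).
\]
\end{theorem}

\begin{proof}
Let $h$ be the limit along $\mathcal U$, which is finite by Lemma~\ref{sections}. Since $\mathcal U$ is arbitrary, it suffices to prove that $h=\gamma(V)$.

\emph{Proof that $h\ge\gamma(V)$.} Reduce a test datum mod $p$ and apply $\Car^{-1}$. We get a map $\Car^{-1}\E\to\bigoplus f_i^*F^*V$ with kernel $\Car^{-1}\ker\phi$. By Lemma~\ref{slopes},
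\[
\mu_{\max}(\Car^{-1}\ker\phi)\le-\frac p{\rk\E}+O(1),\qquad
\mu_{\min}(\Car^{-1}\E)\ge\frac p{\rk\E}-O(1).
\]
So the kernel has no sections, and $H^2(\Car^{-1}\E)=0$. With Lemma~\ref{sections}(ii), this gives
\[
\Big(\sum\deg f_i\Big)h^0(F^*V)+O(p)\ge\chi(\Car^{-1}\E)=p^2\ch_2(\E)+O(p).
\]

\emph{Proof that $h\le\gamma(V)$.} Fix $\epsilon$ and carry out the construction of Section~\ref{bundles}. If $r=0$, then $h\le c_0\epsilon$ by \eqref{BN}. Suppose $r>0$, and let $N$ be large.

Put $\mathcal V=\bigoplus(f_i\tau)^*V$. Adjunction gives a horizontal map $(f\tau)^*E\to F^*\mathcal V$, which is generically an isomorphism. Hence $\alpha$ gives a horizontal map $\tau^*P\to F^*\mathcal V$. The connection on $F^*\mathcal V$ is regular and $A'$ is generated by derivatives, so this map extends to $\alpha'\colon A'\to F^*\mathcal V$. Let $B'$ be its kernel. By Lemma~\ref{nilpotent} and (a) of Section~\ref{background},
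\[
A'=\Car^{-1}(\E,\theta),\qquad\alpha'=\Car^{-1}\phi,
\]
for a nilpotent Higgs bundle $(\E,\theta)$ and a Higgs map $\phi\colon(\E,\theta)\to(\mathcal V,0)$.

We check the slope conditions. Put $L'=\tau^*L$. Separable pullback preserves semistability, and curves contracted by $f\tau$ do not affect $L'$-degrees. So Lemmas~\ref{tilt}(i) and \ref{round} give
\[
\frac{\mu_{\min,L'}(A')}{\deg\tau}\ge\frac{na}2,\qquad
\frac{\mu_{\max,L'}(B')}{\deg\tau}\le-\frac{na}2+\frac{pr}{N}L\cdot D+O(1).
\]
For $N$ large, the last expression is at most $-na/4$.

Let $H'$ be a bounded ample divisor on $Y'$. The bundle $A'((2a+1)L')$ is generically globally generated, and $c_1(A')$ is a combination of $L'$ and the components of $D'$ with coefficients $O(p)$. Thus all Harder-Narasimhan slopes of $A'$ with respect to $H'$ are $O(p)$. For a large fixed $j$, the polarization $H=H'+jL'$ therefore has $\mu_{\min}(A')>0$ and $\mu_{\max}(B')<0$. Since $\Car^{-1}$ is exact and multiplies degrees by $p$, the pair $(\E,\phi)$ is a test datum in characteristic $p$.

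These data are bounded. Indeed, the slopes of Higgs subsheaves of $\E$ are bounded above, so $\mu_{\max}(\E)$ is bounded above by Lemma~\ref{slopes}. The numbers $c_1(\E)\cdot H$ and $c_1(\E)\cdot K_{Y'}$ are bounded. The number $\ch_2(\E)=\ch_2(A')/p^2$ is bounded below by Lemma~\ref{round} and \eqref{BN}. By (c) of Section~\ref{background}, $\E$ is bounded. Then $\theta$ and $\phi$ are bounded as well, being sections of bounded sheaves.

We thus obtain a test datum over $\Qb$. Since $\sum\deg(f_i\tau)=n\deg\tau$, Lemma~\ref{round} and \eqref{BN} give
\[
\gamma(V)\ge\frac{\ch_2(\E)}{n\deg\tau}\ge h-c_0\epsilon-\frac{C}{nN}.
\]
Let $N\to\infty$, and then $\epsilon\to0$.
\end{proof}

We return to rings. From here on, estimates hold for all large $p$. We extend scalars to $\Qb$ and $k_p$, and write $\ell_q(M)=\ell(M_p/I_p^{[q]}M_p)$ for $q=p^n$. The following lemma needs no grading. Uniform estimates of this kind are known \cite{PY,Tr3,Sm}, and we include a short proof.

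\begin{lemma}\label{uniform}
Let $\mathfrak p_i$ be the minimal primes of $R$ of dimension $d$, and let $R_i$ be the normalization of $R/\mathfrak p_i$. Uniformly in $n\ge1$,
\[
\ell_q(R)=\sum_i\operatorname{length}(R_{\mathfrak p_i})\,\ell_q(R_i)+O(q^{d-1}),\qquad
\frac{\ell_q(R)}{q^d}=\frac{\ell_p(R)}{p^d}+O\Big(\frac1p\Big).
\]
\end{lemma}

\begin{proof}
Let $M$ be a fixed finite module of dimension less than $d$. Then $\ell_q(M)=O(q^{d-1})$ uniformly, by generic freeness of $\operatorname{gr}_IM$ and the inclusion $I^{cq}\subset I^{[q]}$ for a fixed $c$. Two modules that are isomorphic at each $\mathfrak p_i$ admit maps in both directions with cokernels of dimension less than $d$. So their functions $\ell_q$ differ by $O(q^{d-1})$.

Choose coefficient fields for the Artinian rings $R_{\mathfrak p_i}$. They give an embedding $\sigma\colon\prod R/\mathfrak p_i\to\prod R_{\mathfrak p_i}$. Let $R'$ be the ring generated by the images of $\sigma$ and of $R$. For $x\in R$, the element $x-\sigma(x)$ is nilpotent. So $R'$ is finite over both rings, and $I^{[q]}R'_p=\sigma(I)^{[q]}R'_p$ for large $p$. Comparing $R'$ with $R$ as an $R$-module, and with $\bigoplus R_i^{\operatorname{length}R_{\mathfrak p_i}}$ through $\sigma$, gives the first formula.

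For the second, we may now assume that $R$ is a domain. Take a Noether normalization $T\subset R$, and let $c\ne0$ be the discriminant of a generic basis of $R$ over $T$. Put $q'=q/p$, $M=R_p[T_p^{1/q'}]$ and $M'=R_p^{1/q'}$. By separability, $M$ is free of rank $q'^d$ over $R_p$, and the discriminant gives $cM'\subset M\subset M'$. The colengths of $I_p^{[p]}$ on $M$ and $M'$ are $q'^d\ell_p(R)$ and $\ell_q(R)$. Their difference is bounded by the larger of its colengths on $M/cM$ and $M'/cM'$. These are at most $q'^d\ell_p(R/c)$ and $q'\ell_q(R/c)$, and both are $O(q^d/p)$.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be a finitely generated $\Z^l$-graded $\Z$-algebra of complexity at most two, and let $d=\dim R_\Q$. Let $I$ be a homogeneous ideal with $R_\Q/IR_\Q$ finite-dimensional. Then $\eHK^\infty(I,R)$ exists, and $\ell(R_p/I_p^{[p^n]})/p^{nd}$ converges to it as $p\to\infty$, uniformly in $n\ge1$.
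\end{theorem}

\begin{proof}
By Lemma~\ref{uniform}, it is enough to show that $\ell_p(R)/p^d$ converges when $R$ is a normal domain over $\Qb$. We may assume that the degrees generate $\Z^l$. After adjoining variables of degree zero to both $R$ and $I$, we may also assume that $d=l+2$.

\emph{Reduction to syzygies.} Let $x_j$ be homogeneous generators of $R$, and let $S$ be the normalization of $\Qb[z,x_jz]\subset R[z]$. It is graded by $\Z\times\Z^l$; write $S_m$ for the part of $z$-degree $m$. Then $\Spec R$ is open in $\Proj S$, and the finite scheme defined by $I$ is closed there. Choose generators $f_i\in S$ of its ideal sheaf, homogeneous of degrees $u_i=(d_i,w_i)$, and fix $N>\sum d_i$.

Consider the Koszul complex of the $f_i^p$ on $\Proj S_p$, twisted by $Np$. Its homology has finite length. For large $p$ its terms have no higher cohomology, and their sections are sums of graded pieces of $S_p$. Taking global sections therefore commutes with taking homology, and
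\[
\ell_p(R)=\dim S_{Np}-\sum_i\dim S_{(N-d_i)p}+\dim\operatorname{Syz}(f_i^p)_{Np}.
\]
The first two terms are given by the Hilbert polynomial of $S$, of degree $d$. So only the syzygies remain.

\emph{Passage to a surface.} Let $\Lambda\subset\mathbb R^{l+1}$ be the cone spanned by the degrees of $S$. By \cite[Theorems 3.1 and 3.4]{AH}, there are a projective surface $X$ and a continuous, homogeneous, rational piecewise linear map $\DD$ from $\Lambda$ to divisors with fixed support $\Sigma$, such that
\[
S=\bigoplus_{u\in\Lambda\cap\Z^{l+1}}H^0\big(X,\O(\lfloor\DD(u)\rfloor)\big).
\]
Moreover, the relative spectrum of $\bigoplus\O(\lfloor\DD(u)\rfloor)$ is proper and birational over $\Spec S$. This morphism spreads out and $S_p$ is normal for large $p$, so the same description holds for $S_p$. We may take $X$ smooth and $\Sigma$ with simple normal crossings, and we view the $f_i$ as rational functions on $X$.

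For $v\in\{N\}\times\mathbb R^l$ put
\[
W_p(v)=\ker\Big(\bigoplus_{i:\,v-u_i\in\Lambda}\O(\lfloor p\DD(v-u_i)\rfloor)\xrightarrow{\ (f_i^p)\ }k_p(X)\Big),\qquad
\sigma_p(v)=\frac{h^0(W_p(v))}{p^2}.
\]
Then
\begin{equation}\label{riemann}
p^{-d}\dim\operatorname{Syz}(f_i^p)_{Np}=p^{-l}\sum_{w\in\Z^l}\sigma_p(N,w/p).
\end{equation}

\emph{Convergence.} Let $v$ be rational. Take a Kawamata cover $\tau\colon Y\to X$ on which all the divisors $\DD(v-u_i)$ become integral, and put
\[
V_v=\ker\Big(\bigoplus_{i:\,v-u_i\in\Lambda}\O(\tau^*\DD(v-u_i))\xrightarrow{\ (f_i)\ }\Qb(Y)\Big).
\]
This sheaf is reflexive, so it is a vector bundle. Frobenius is flat on $Y$, so
\[
\tau^*W_p(v)\subset F^*V_v\subset\tau^*W_p(v)(\tau^*\Sigma).
\]
By Lemma~\ref{sections}(ii) and Theorem~\ref{surface}, $\sigma_p(v)\to\gamma(V_v)/\deg\tau$.

The functions $\sigma_p$ are uniformly bounded and supported in a fixed polytope. Divide it into finitely many rational polyhedral regions on which the set $\{i:v-u_i\in\Lambda\}$ is constant. Adding a component of $\Sigma$ to one of the divisors changes $h^0$ by $O(p)$. So on each region
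\[
|\sigma_p(v)-\sigma_p(v')|\le c\,\big(|v-v'|+1/p\big),
\]
with $c$ independent of $p$. Hence the $\sigma_p$ converge uniformly to a function that is Lipschitz on each region. The Riemann sums \eqref{riemann} converge to its integral.
\end{proof}

\begin{cor}
Suppose that $R$ is positively graded with $R_0=\Z$, and that $R_\Q$ is a Gorenstein domain of dimension three. Then the $F$-signature of $R_p$ at the vertex converges as $p\to\infty$.
\end{cor}

\begin{proof}
Let $J$ be a homogeneous parameter ideal of $R_\Q$. By \cite{HuL}, for large $p$ the $F$-signature equals $\eHK(J_p,R_p)-\eHK((J:R_+)_p,R_p)$.
\end{proof}

In the setting of \cite{BLM} we can also give the exact order of the error. This needs nothing beyond Trivedi's estimates; the point is that the first-order terms cancel.

\begin{theorem}\label{curves}
Let $R$ be a standard-graded flat $\Z$-domain whose fibers $R_p$ are geometrically normal two-dimensional domains for almost all $p$. Let $I=(f_1,\dots,f_m)$ be a homogeneous $R_+$-primary ideal. Then, uniformly in $n\ge1$,
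\[
\frac{\ell(R_p/I_p^{[p^n]})}{p^{2n}}=\eHK^\infty(I,R)+O\Big(\frac1{p^2}\Big).
\]
The exponent $2$ cannot be increased.
\end{theorem}

\begin{proof}
Let $\delta$ and $g$ be the degree and genus of the curve $\Proj R_p$, and let $d_i=\deg f_i$. Consider a bundle $W$ of bounded rank, with Harder-Narasimhan ranks $\rho_i$ and slopes $-\delta\lambda_i$. By Riemann-Roch and Serre duality,
\[
h^0(W(j))=\sum_{\lambda_i\le j}\rho_i\big(\delta(j-\lambda_i)+1-g\big),
\]
unless some slope of $W(j)$ lies in $[0,2g-2]$. This excludes a bounded number of values of $j$, and for each of them the error is bounded. So for large $M$,
\[
\sum_{j\le M}h^0(W(j))=\sum_i\rho_i\Big(\frac\delta2(M-\lambda_i)^2+\Big(\frac\delta2+1-g\Big)(M-\lambda_i)\Big)+O(1).
\]
Apply this to the three terms of $0\to F^{n*}\mathcal S\to\bigoplus\O(-qd_i)\to\O\to0$, where $\mathcal S$ is the syzygy bundle. Rank and degree are additive, so only the squares survive:
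\[
\ell_q(R)=\frac\delta2\Big(\sum\rho_i\lambda_i^2-q^2\sum d_i^2\Big)+O(1),
\]
where $\rho_i$ and $\lambda_i$ now belong to $F^{n*}\mathcal S$.

Let $r_k$ and $-\delta\nu_k$ be the Harder-Narasimhan ranks and slopes of $\mathcal S$; they are independent of large $p$. By \cite[Lemmas 1.8 and 1.14]{Tr2}, for large $p$ and all $n$ the filtration of $F^{n*}\mathcal S$ refines the pullback of that of $\mathcal S$. Moreover, in the $k$th block $\lambda_i=q\nu_k+\varepsilon_i$, with $\varepsilon_i=O(q/p)$ uniformly in $n$. Comparing degrees gives $\sum\rho_i\varepsilon_i=0$ in each block. Hence
\[
\sum\rho_i\lambda_i^2=q^2\sum r_k\nu_k^2+O(q^2/p^2),
\]
and the estimate follows.

For the maximal ideal of $\Z[x,y,z]/(x^4+y^4+z^4)$, one has $\eHK=3+1/p^2$ when $p\equiv\pm3\pmod 8$, while $\eHK^\infty=3$ \cite{HM,Mo2}. So the exponent is optimal.
\end{proof}

\section{Sums in Disjoint Variables}
\label{sums}

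The method of Han and Monsky \cite{HM}, in the integral form given to it by Meng \cite{Me}, carries Theorem~\ref{main} to hypersurfaces of arbitrarily large complexity.

Call a nonzero polynomial in $m$ variables, with integer coefficients and no constant term, \emph{small} if it is homogeneous for a grading in which the degrees of the variables generate a group of rank at least $m-2$. Polynomials in two variables, quasi-homogeneous polynomials in three variables, and trinomials in any number of variables are small.

\begin{theorem}
Let $f_1,\dots,f_s$, with $s\ge2$, be small polynomials in disjoint sets of variables $\mathbf x_1,\dots,\mathbf x_s$. The conclusion of Theorem~\ref{main} holds for
\[
R=\Z[\mathbf x_1,\dots,\mathbf x_s]/(f_1+\dots+f_s)
\]
and the ideal generated by the variables.
\end{theorem}

\begin{proof}
Let $m_i$ be the number of variables in $\mathbf x_i$, and put $M_i=\mathbb F_p[\mathbf x_i]/(\mathbf x_i)^{[p]}$. Let $\mu_{i,p}$ be the measure on $[0,1]$ that places mass $p^{1-m_i}$ at $b/p$ for each Jordan block of size $b$ of $f_i$ on $M_i$. Its total mass is bounded, because $\ell(M_i/f_iM_i)=O(p^{m_i-1})$.

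Let $t=j/N\in(0,1]$ be rational. The ring $\Z[\mathbf x_i,w]/(w^N-f_i)$ has complexity at most two. In its reduction, the $p$th Frobenius power of $(\mathbf x_i,w^j)$ has colength
\[
N\,\ell(M_i/f_i^{\lceil tp\rceil}M_i)+O(p^{m_i-1})=Np^{m_i}\int\min(x,t)\,d\mu_{i,p}+O(p^{m_i-1}).
\]
So these integrals converge by Theorem~\ref{main}. The functions $\min(x,t)$ span a dense subspace of the continuous functions vanishing at $0$. Hence $\mu_{i,p}$ converges against every such function.

For $1\le b_i\le p$, let $D_p(b)$ be the colength of $(y_1^{b_1},\dots,y_s^{b_s},\sum y_i)$ in $\mathbb F_p[y_1,\dots,y_s]$. By \cite[Theorem 2.20]{HM}, it is the sum over $\lambda\in\Z$ of the coefficients of $T^{\lfloor\sum(b_i-1)/2\rfloor+\lambda p}$ in $\prod(1-T^{b_i})/(1-T)$. Expanding as in \cite[\S2]{GM} gives $D_p(b)=p^{s-1}g(b/p)+O(p^{s-2})$ uniformly, where
\[
g(x)=\frac1{2^{s-1}(s-1)!}\sum_{\lambda\in\Z}\ \sum_{\epsilon\in\{\pm1\}^s}\epsilon_1\cdots\epsilon_s\max\Big(0,\sum\epsilon_ix_i-2\lambda\Big)^{s-1}.
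\]
Decomposing $\bigotimes M_i$ into tensor products of Jordan blocks, we get
\[
\frac{\ell_p(R)}{p^d}=\int g\,d\mu_{1,p}\cdots d\mu_{s,p}+O\Big(\frac1p\Big).
\]
The function $g$ is continuous and vanishes when any coordinate does. So it is a uniform limit of sums of products of one-variable functions vanishing at $0$, and the integral converges. Lemma~\ref{uniform} completes the proof.
\end{proof}

\begin{remark}
The Question remains open in complexity three, for example for general nongraded rings of dimension three. On a threefold the destabilizing object is a complex whose cohomology can have torsion, and it is no longer determined by lattices along divisors. Also, the proof of Theorem~\ref{surface} is not effective, so we obtain no rate of convergence in complexity two.
\end{remark}

\begin{thebibliography}{LLPZ}

\bibitem[AH]{AH} K. Altmann and J. Hausen, \emph{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006).

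\bibitem[AB]{AB} D. Arcara and A. Bertram, \emph{Bridgeland-stable moduli spaces for $K$-trivial surfaces}, J. Eur. Math. Soc. 15 (2013).

\bibitem[Br]{Br} H. Brenner, \emph{The rationality of the Hilbert-Kunz multiplicity in graded dimension two}, Math. Ann. 334 (2006).

\bibitem[BLM]{BLM} H. Brenner, J. Li and C. Miller, \emph{A direct limit for limit Hilbert-Kunz multiplicity for smooth projective curves}, J. Algebra 372 (2012).

\bibitem[Bri]{Bri} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[CR]{CR} J. Castillo-Rey, \emph{Limit $F$-invariants of the simple singularities and the Fermat hypersurfaces}, arXiv:2609.39133.

\bibitem[DI]{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

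\bibitem[Fe]{Fe} S. Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing}, J. Reine Angew. Math. 765 (2020).

\bibitem[GL]{GL} R. G\'erard and A. H. M. Levelt, \emph{Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires}, Ann. Inst. Fourier 23 (1973).

\bibitem[GM]{GM} I. Gessel and P. Monsky, \emph{The limit as $p\to\infty$ of the Hilbert-Kunz multiplicity of $\sum x_i^{d_i}$}, arXiv:1007.2004.

\bibitem[HM]{HM} C. Han and P. Monsky, \emph{Some surprising Hilbert-Kunz functions}, Math. Z. 214 (1993).

\bibitem[HuL]{HuL} C. Huneke and G. Leuschke, \emph{Two theorems about maximal Cohen-Macaulay modules}, Math. Ann. 324 (2002).

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Ka1]{Ka1} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

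\bibitem[Ka2]{Ka2} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).

\bibitem[LR]{LR} M. Lahoz and A. Rojas, \emph{Chern degree functions}, arXiv:2105.03263.

\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LLPZ]{LLPZ} C. Li, Z. Liu, A. Perry and X. Zhao, \emph{Generalized Bogomolov-Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem[Me]{Me} C. Meng, \emph{Limits of $F$-invariants and Riemann-Stieltjes integral}, arXiv:2507.13898.

\bibitem[Mo1]{Mo1} P. Monsky, \emph{The Hilbert-Kunz function}, Math. Ann. 263 (1983).

\bibitem[Mo2]{Mo2} P. Monsky, \emph{The Hilbert-Kunz multiplicity of an irreducible trinomial}, J. Algebra 304 (2006).

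\bibitem[OV]{OV} A. Ogus and V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

\bibitem[PY]{PY} F. P\'erez and Y. Yao, \emph{Uniformity in reduction to characteristic $p$}, Amer. Math. Soc. meeting abstract 1117-13-522.

\bibitem[SB]{SB} N. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998).

\bibitem[Sm]{Sm} I. Smirnov, \emph{On semicontinuity of multiplicities in families}, Doc. Math. 25 (2020).

\bibitem[Tr1]{Tr1} V. Trivedi, \emph{Semistability and Hilbert-Kunz multiplicities for curves}, J. Algebra 284 (2005).

\bibitem[Tr2]{Tr2} V. Trivedi, \emph{Hilbert-Kunz multiplicity and reduction mod $p$}, Nagoya Math. J. 185 (2007).

\bibitem[Tr3]{Tr3} V. Trivedi, \emph{Towards Hilbert-Kunz density functions in characteristic $0$}, arXiv:1601.01775.

\end{thebibliography}

\end{document}
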